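# The gap theorem for totally disconnected locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compactly generated totally disconnected locally compact group with no compact open normal subgroup has growth at least $e^{c\sqrt n}$ and return probability at most $e^{-cn^{1/3}}$. The second bound is optimal. Grigorchuk's Gap Conjecture thus holds for all such groups, and every vertex-transitive graph of growth $e^{o(\sqrt n)}$ is quasi-isometric to a Cayley graph. The proof rests on an inequality that bounds the finite quotients of a vertex stabiliser in terms of Følner sets. We conclude with a restriction on compact open subgroups at the opposite extreme from amenability: modulo a compact normal subgroup, every totally disconnected locally compact Kazhdan group has an open prosolvable subgroup.

## 1. Introduction

This paper asks how far the large-scale behaviour of a totally disconnected locally compact (t.d.l.c.) group controls its topology. Wesolek [23] introduced the elementary groups, which are the second countable t.d.l.c. groups assembled from profinite and discrete pieces. He proved that certain hypotheses on a compact open subgroup force a group to be elementary. He later asked whether global hypotheses do the same, and in particular whether subexponential growth does; see [3, §9].

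The model for such a statement is due to Trofimov [21] and Losert [12]: a compactly generated t.d.l.c. group of polynomial growth has a compact open normal subgroup. This result carries Gromov's theorem from Cayley graphs to all vertex-transitive graphs. It has been extended to near polynomial growth by Trofimov [20] and made finitary by Tessera and Tointon [19]. It fails for subexponential growth, by examples of Cornulier [6].

Between these two regimes lies the threshold of Grigorchuk's Gap Conjecture [9]. The conjecture predicts that a finitely generated group of superpolynomial growth grows at least as fast as $e^{c\sqrt n}$. Its probabilistic counterpart predicts a return probability of at most $e^{-cn^{1/3}}$. We prove both bounds for every compactly generated t.d.l.c. group that is not compact-by-discrete.

### 1.1. Statement of results

For a connected, locally finite, vertex-transitive graph $X$, we write $B_n$ for the ball of radius $n$ about a base vertex $o$. We write $p_n$ for the probability that the simple random walk from $o$ is at $o$ at time $n$. For a set of vertices $F$, we write $\partial F$ for the set of edges with exactly one end in $F$.

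**Theorem 1.1.** *Let $G$ be a compactly generated t.d.l.c. group with no compact open normal subgroup, and let $X$ be a Cayley–Abels graph for $G$. Then there is $c>0$ such that*

1. *$|\partial F|\ge c|F|/\log(2|F|)$ for every non-empty finite set $F$ invariant under the stabiliser of $o$;*
2. *$|B_n|\ge e^{c\sqrt n}$ for all $n\geq 1$; and*
3. *$p_{2n}\le e^{-cn^{1/3}}$ for all $n\geq 1$.*

The exponent in (3) cannot be improved; see Example 6.1. Theorem 1.1 extends the conclusions of Trofimov and Losert to the whole range of the Gap Conjecture.

**Corollary 1.2.** *Let $X$ be a connected, locally finite, vertex-transitive graph such that*
$$\liminf_{n\to\infty}\frac{\log|B_n|}{\sqrt n}=0\qquad\text{or}\qquad\liminf_{n\to\infty}\frac{-\log p_{2n}}{n^{1/3}}=0.$$
*Then $\operatorname{Aut}(X)$ has a compact open normal subgroup. In particular, $\operatorname{Aut}(X)$ is elementary, and $X$ is quasi-isometric to a Cayley graph.*

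The Gap Conjecture for vertex-transitive graphs is therefore equivalent to the Gap Conjecture for finitely generated groups. Partial results transfer in the same way; see Corollary 7.1.

**Corollary 1.3.** *Let $G$ be a locally compact group with left Haar measure $\mu$, generated by a compact symmetric identity neighbourhood $S$. If $\liminf \log\mu(S^n)/\sqrt n=0$, then $G/K$ is a Lie group for some compact normal subgroup $K$.*

The main step towards Theorem 1.1 is an inequality that remains informative far beyond the gap. It involves the following measure of the size of a compact open subgroup.

**Definition 1.4.** Let $G\le\operatorname{Aut}(X)$ be closed and vertex transitive. Let $U$ be the stabiliser of $o$, and let $U_n$ be the pointwise stabiliser of $B_n$. The **stabiliser growth** of $G$ is the function $h(n):=\log|U:U_n|$.

**Theorem 1.5.** *Suppose $X$ is infinite and the locally elliptic radical of $G$ meets $U$ trivially. Then there is $c>0$ such that every non-empty finite $U$-invariant set $F$ satisfies*
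$$\log|F|\ \ge\ c\,h\big(\lfloor c|F|/|\partial F|\rfloor\big).$$

**Corollary 1.6.** *Under the hypotheses of Theorem 1.5, let $0<\alpha<1$.*

1. *If $\log|B_n|=O(n^\alpha)$, then $h(n)=O(n^{\alpha/(1-\alpha)})$.*
2. *If $-\log p_{2n}=O(n^\alpha)$, then $h(n)=O(n^{2\alpha/(1-\alpha)})$.*

Our last result concerns Kazhdan's property (T). Call a t.d.l.c. group **locally prosolvable** if it has a prosolvable compact open subgroup.

**Theorem 1.7.** *If $G$ is a t.d.l.c. group with property* (T), *then $G/K$ is locally prosolvable for some compact normal subgroup $K$. In particular, every topologically simple t.d.l.c. group with property* (T) *is locally prosolvable.*

Caprace and Monod ask whether a non-discrete, compactly generated, topologically simple t.d.l.c. group with non-trivial centraliser lattice can have property (T) [3, §5]. Theorem 1.7 excludes every such group that is not locally prosolvable.

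**Remark 1.8.** We do not settle that question in the locally prosolvable case. We answer Wesolek's question on subexponential growth only in the range of Corollary 1.2. Nor do we decide whether a non-discrete, compactly generated, topologically simple t.d.l.c. group can be amenable, although Theorem 1.5 applies to all of these groups.

**Remark 1.9.** Several ingredients are borrowed. Proposition 3.1 follows the pattern of Milnor's finite generation lemma [13] and of Erschler's isoperimetric inequality for wreath products [8]. The induction on the degree of a Cayley–Abels graph goes back to Trofimov and is used in [23]. Compactness of the set of elements that fix a vertex and move one of its neighbours is exploited in [2]. The subgroups in Section 8 are profinite versions of the perfect single-headed subnormal subgroups of Wielandt [24]. Subnormal methods were used to restrict compact open subgroups, under a different hypothesis, by Caprace and Le Boudec [4].

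### 1.2. Structure of the paper

Section 2 fixes notation and collects background. Sections 3 and 4 give two lower bounds on the size of a Følner set. The first comes from an ascending chain of open subgroups, and the second, Theorem 1.5, from a descending chain. Section 5 combines them to prove Theorem 1.1. Section 6 shows the exponents are sharp, and Section 7 deduces the corollaries. Section 8 proves Theorem 1.7 and can be read on its own.

## 2. Generalities

### 2.1. Notations

Graphs are simple, and logarithms are natural. In Sections 2–5, $X$ is a connected graph of finite degree $d$, and $G\le\operatorname{Aut}(X)$ is closed and vertex transitive. We keep the notation of Definition 1.4 and write $|g|$ for the distance from $o$ to $g.o$. For a non-empty finite set of vertices $F$, we put
$$\varepsilon(F):=|\partial F|/|F|.$$

### 2.2. Basic theory

A **Cayley–Abels graph** for a t.d.l.c. group is a connected locally finite graph on which the group acts vertex transitively with compact open stabilisers. Every compactly generated t.d.l.c. group has one; see [11]. The action has compact kernel and closed image. It therefore suffices to prove Theorem 1.1 for closed vertex-transitive subgroups of $\operatorname{Aut}(X)$.

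A locally compact group is **locally elliptic** if each of its compact subsets lies in a compact subgroup. By a theorem of Platonov [16], $G$ has a largest locally elliptic closed normal subgroup, the **locally elliptic radical** $\operatorname{Rad}_{\mathcal{LE}}(G)$.

**Theorem 2.1** (Soardi, Woess [18]). *If $\inf_F\varepsilon(F)=0$, then $G$ is unimodular.*

**Observation 2.2.**

1. Every non-trivial element of $U$ is conjugate in $G$ to an element of $U\setminus U_1$.
2. If $G$ is not discrete, then $h(n)\ge n\log 2$ for all $n$.

*Proof.* As $X$ is connected, a non-trivial element of $U$ fixes some vertex and moves one of its neighbours. This gives (1). For (2), suppose $U_n=U_{n+1}$. Then $U_n\le sU_ns^{-1}$ whenever $|s|\le 1$. These elements $s$ form a symmetric generating set, so $U_n$ is normal in $G$. It then fixes every vertex, and $G$ is discrete. ∎

### 2.3. Random elements

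Suppose $G$ is unimodular, and normalise its Haar measure by $\mu(U)=1$. For a non-empty finite set $F$, the set $\tilde F:=\{g\in G\mid g.o\in F\}$ has measure $|F|$. A **random element over $F$** is an element of $\tilde F$ chosen according to normalised Haar measure.

**Lemma 2.3.** *Suppose $G$ is unimodular, and let $g$ be a random element over $F$. For every $a\in G$ and every Borel set $E\subseteq G$,*
$$|\mathbb P(ga\in E)-\mathbb P(g\in E)|\le|a|\,\varepsilon(F).$$

*Proof.* The element $ga$ is uniformly distributed on $\tilde Fa$, so it suffices to show $\mu(\tilde Fa\setminus\tilde F)\le|a||\partial F|$. This is clear if $|a|=0$. Suppose $|a|=1$. If $g\in\tilde F$ and $ga\notin\tilde F$, then $g.o$ is a vertex of $F$ with a neighbour outside $F$, and there are at most $|\partial F|$ such vertices. In general, $a$ is a product of $|a|$ elements of length one, and the bound follows from the right invariance of $\mu$. ∎

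### 2.4. Return probabilities

The next lemma is a standard level-set argument. We include the proof because we need the resulting set to be $U$-invariant.

**Lemma 2.4.** *Suppose $X$ is infinite. Let $n\ge1$, and put $\lambda_n:=1-\log p_{2n}$. There is a non-empty finite $U$-invariant set $F$ with*
$$\varepsilon(F)\le3d\sqrt{\lambda_n/n}\qquad\text{and}\qquad\log(2|F|)\le4\lambda_n.$$

*Proof.* Let $Q$ be the average of the identity and the transition operator of the simple random walk, so $0\le Q\le I$ on $\ell^2(X)$. Put $q_j:=\langle Q^j\delta_o,\delta_o\rangle$ and write $q_{2n}=e^{-L}$. The sequence $(p_{2j})$ is non-increasing, so the binomial expansion gives $q_{2n}\ge p_{2n}/2$. Hence $L\le\lambda_n$.

The function $f:=Q^n\delta_o$ is $U$-invariant, with $\|f\|_1=1$ and $\|f\|_2^2=e^{-L}$. By the Cauchy–Schwarz inequality, the ratios $q_{2j+2}/q_{2j}$ are non-decreasing, so $q_{2n+2}/q_{2n}\ge e^{-L/n}$. Summing over the edges,
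$$\sum_{\{v,w\}}(f(v)-f(w))^2=2d\langle(I-Q)f,f\rangle\le2d(q_{2n}-q_{2n+2})\le2d\,\frac Ln\,e^{-L}.$$

Put $\varphi:=\max(f-e^{-L}/4,0)$. The support of $\varphi$ has at most $4e^L$ points. Since $\varphi^2\ge f^2-fe^{-L}/2$, we have $\|\varphi\|_2^2\ge e^{-L}/2$. Truncation does not increase differences, so the Cauchy–Schwarz inequality gives
$$\sum_{\{v,w\}}|\varphi(v)^2-\varphi(w)^2|\le\Big(4d\,\frac Ln\,\|\varphi\|_2^2\Big)^{1/2}\big(2d\|\varphi\|_2^2\big)^{1/2}\le3d\sqrt{L/n}\,\|\varphi\|_2^2.$$
With $F_t:=\{\varphi^2>t\}$, the left side equals $\int_0^\infty|\partial F_t|\,dt$, while $\|\varphi\|_2^2=\int_0^\infty|F_t|\,dt$. Some non-empty $F_t$ thus has $\varepsilon(F_t)\le3d\sqrt{L/n}$. This set is $U$-invariant, and $\log(2|F_t|)\le\log8+L\le4\lambda_n$. ∎

## 3. Compact generation of normal subgroups

Our first bound comes from subgroups that contain $U$.

**Proposition 3.1.** *Suppose $\inf_F\varepsilon(F)\log(2|F|)=0$. If $N$ is the closed normal subgroup of $G$ generated by a compact set, then $N$ is compactly generated.*

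*Proof.* By Theorem 2.1, $G$ is unimodular. Let $Y$ be the given compact set, enlarged to contain $N\cap U$. Put $C:=\max_{y\in Y}|y|$ and
$$N_m:=\langle bYb^{-1}\mid b\in G,\ |b|\le m\rangle .$$
Each $N_m$ is compactly generated, open in $N$, and normalised by $U$. The union of the $N_m$ is $N$. If $N_m=N_{m+1}$, then $N_m$ is normalised by every $s$ with $|s|\le1$, so $N=N_m$ and we are done.

Suppose for contradiction that the chain is strictly increasing. Put $O_m:=N_mU$, so that $O_m\cap N=N_m$. For each $m\ge1$, there is a conjugate $a_m$ of an element of $Y$ with
$$a_m\in O_m\setminus O_{m-1}\qquad\text{and}\qquad|a_m|\le2m+C.$$
Let $g$ be a random element over a finite set $F$, and write $\mathrm H$ for Shannon entropy.

**Claim.** $\mathrm H(gO_{m-1}\mid gO_m)\ge\frac12\big(1-|a_m|\varepsilon(F)\big)$.

*Proof of Claim.* Let $Z$ be a left coset of $O_m$ that meets $\tilde F$, and condition on $g\in Z$. Let $Z'\subseteq Z$ be a most likely left coset of $O_{m-1}$, and let $\theta$ be its conditional probability.

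Right multiplication by $a_m$ preserves both $Z$ and $\mu$, and the elements $g$ and $ga_m$ cannot both lie in $Z'$. Therefore
$$\mathbb P(ga_m\in\tilde F\mid g\in Z)\le2(1-\theta).$$
On the other hand, the entropy of $gO_{m-1}$ given $g\in Z$ is at least $-\log\theta\ge1-\theta$. Averaging over $Z$ and applying Lemma 2.3 proves the claim. ∎

The coset $gO_0$ is determined by $g.o$, so it takes at most $|F|$ values. By the chain rule for entropy,
$$\log|F|\ge\sum_{m=1}^M\mathrm H(gO_{m-1}\mid gO_m)\ge M/4$$
whenever $(2M+C)\varepsilon(F)\le1/2$. Hence $\varepsilon(F)\log|F|\ge1/32$ once $\varepsilon(F)$ is small enough. This contradicts the hypothesis. ∎

## 4. Stabiliser growth

Our second bound comes from subgroups of $U$. A Følner set yields a random conjugate $P$ of $U$ whose law is almost invariant under conjugation. If the Følner set is small, then $P\cap U$ has small index in $U$, so $P$ covers most factors of any long subnormal series of $U$. Almost invariance then makes $P$ approximate many prescribed conjugates of one element at the same time. We first show that no compact subgroup can do so.

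### 4.1. Preliminaries

**Lemma 4.1.** *Suppose $\operatorname{Rad}_{\mathcal{LE}}(G)\cap U=\{1\}$. There are a non-empty finite set $A\subseteq G$ and an integer $r\ge1$ such that, for each $x\in U\setminus U_1$, no compact subgroup of $G$ meets all of the sets $axU_ra^{-1}$ with $a\in A$.*

*Proof.* We first find $A$ and $r$ for a single $x\in U\setminus U_1$.

There is a finite set $D\subseteq G$ for which $O:=\langle U,\ bxb^{-1}\mid b\in D\rangle$ is not compact. Otherwise, the directed union of these groups over all finite $D$ is an open locally elliptic subgroup. It contains the closed normal subgroup generated by $x$, which puts $x$ in $\operatorname{Rad}_{\mathcal{LE}}(G)$.

Let $N$ be the abstract subgroup generated by the elements $ubxb^{-1}u^{-1}$ with $u\in U$ and $b\in D$. Then $O=NU$. The set
$$S:=U\cup\bigcup_{b\in D}Ubx^{\pm1}b^{-1}U$$
is a compact symmetric generating set of $O$ with $US=S=SU$. We may write $S=n_1U\cup\dots\cup n_kU$ with each $n_j\in N$.

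If a subgroup $P$ meets each $n_jU$, then $PUS=PS=PU$, so $PU\supseteq O$. Such a subgroup $P$ is not compact.

Choose a non-empty finite set $A$ such that each $n_j$ is a word in the elements $axa^{-1}$ with $a\in A$. By continuity, there is $r\geq 1$ such that the value of this word stays in $n_jU$ when each $axa^{-1}$ is replaced by an arbitrary element of $axU_ra^{-1}$. A subgroup that meets every $axU_ra^{-1}$ therefore meets every $n_jU$, so it is not compact.

The pair $(A,r)$ serves for all elements of $xU_r$, and it continues to do so when $A$ and $r$ are enlarged. Since $U\setminus U_1$ is compact, one pair serves for all of $U\setminus U_1$. ∎

### 4.2. The inequality

*Proof of Theorem 1.5.* If $G$ is not unimodular, then $\varepsilon(F)$ is bounded away from zero by Theorem 2.1. The inequality then holds for small $c$, because $h(0)=0$. It also holds if $U$ is trivial. We thus assume $G$ is unimodular and $U\ne U_1$.

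Take $A$ and $r$ from Lemma 4.1, and put $C:=\max_{a\in A}|a|$. Choose $c_0>0$ with $c_0(1+C)\le1/(2|A|)$. Fix $F$, and put
$$\varepsilon:=\varepsilon(F),\qquad R:=\lfloor c_0/\varepsilon\rfloor .$$
We may assume $R\ge1$, so $\varepsilon\le c_0$.

Let $g$ be a random element over $F$, and put $P:=g^{-1}Ug$. By unimodularity and the $U$-invariance of $F$,
$$|U:U\cap P|=|U:U\cap gUg^{-1}|=|Ug.o|\le|F|.\tag{4.1}$$

**Claim.** *If $x\in U\setminus U_1$ and $|w|\le R$, then $P$ misses $wxU_rw^{-1}$ with probability at least $1/(2|A|)$.*

*Proof of Claim.* For $b\in G$, let $q(b)$ be the probability that $P$ misses $bxU_rb^{-1}$. This is the probability that $(gb)^{-1}U(gb)$ misses $xU_r$, so Lemma 2.3 gives $|q(b)-q(1)|\le|b|\varepsilon$. Since $P$ is compact, Lemma 4.1 gives $\sum_{a\in A}q(a)\ge1$. Hence
$$q(w)\ge\frac1{|A|}-(C+R)\varepsilon\ge\frac1{2|A|}.\qquad∎$$

We now build a chain of open subgroups $U=V_0>V_1>\dots>V_m$ with $V_m\le U_R$. Suppose $V_i$ is defined and does not fix $B_R$ pointwise. Following a geodesic from $o$, we find a vertex $v_i\in B_{R-1}$ fixed by $V_i$ and an element $y_i\in V_i$ that moves a neighbour of $v_i$. Choose $w_i\in G$ with $w_i.o=v_i$, and put
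$$V_{i+1}:=V_i\cap w_iU_rw_i^{-1}.$$
The group $V_{i+1}$ fixes more of $B_R$ than $V_i$ does, so the construction halts. As $V_i\le w_iUw_i^{-1}$, the subgroup $V_{i+1}$ is normal in $V_i$, of index at most $|U:U_r|$. It follows that
$$m\ge h(R)/h(r).\tag{4.2}$$

The element $x_i:=w_i^{-1}y_iw_i$ lies in $U\setminus U_1$, and $y_iV_{i+1}\subseteq w_ix_iU_rw_i^{-1}$. By the claim, $P$ misses $y_iV_{i+1}$ with probability at least $1/(2|A|)$. When it does, $(P\cap V_i)V_{i+1}$ is a proper subgroup of $V_i$. Furthermore,
$$|V_i:P\cap V_i|=|V_i:(P\cap V_i)V_{i+1}|\cdot|V_{i+1}:P\cap V_{i+1}|.$$
We take logarithms, sum over $i<m$, and take expectations. With (4.1) and (4.2), this gives
$$\log|F|\ \ge\ \mathbb E\log|U:U\cap P|\ \ge\ \frac{m\log2}{2|A|}\ \ge\ \frac{\log2}{2|A|\,h(r)}\,h(R).$$
Since $h$ is non-decreasing, the theorem follows. ∎

## 5. The gap theorem

**Theorem 5.1.** *Suppose the infimum of $\varepsilon(F)\log(2|F|)$ over the non-empty finite $U$-invariant sets $F$ is zero. Then $G$ has a compact open normal subgroup.*

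*Proof.* We induct on the degree of $X$. If $G$ is discrete, then the trivial subgroup is as required. This covers all finite graphs, and so the base case. Suppose $G$ is not discrete.

If $\operatorname{Rad}_{\mathcal{LE}}(G)$ meets $U$ trivially, then Theorem 1.5 and Observation 2.2(2) give
$$\log|F|\ge c\lfloor c/\varepsilon(F)\rfloor\log2$$
for all $U$-invariant $F$, contrary to the hypothesis. By Observation 2.2(1), there is therefore an element $x\in\operatorname{Rad}_{\mathcal{LE}}(G)$ that lies in $U\setminus U_1$.

Let $N$ be the closed normal subgroup generated by $x$. It is locally elliptic, and it is compactly generated by Proposition 3.1. Hence $N$ is compact.

Let $\bar X$ be the graph whose vertices are the orbits of $N$, where two distinct orbits are adjacent if they contain adjacent vertices. The group $G$ acts vertex transitively on $\bar X$, and the stabiliser of $N.o$ is the compact open subgroup $UN$. The image $\bar G$ of $G$ in $\operatorname{Aut}(\bar X)$ is thus closed, and it is the quotient of $G$ by a compact normal subgroup.

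Every neighbour of $N.o$ in $\bar X$ contains a neighbour of $o$. Since $x$ places two neighbours of $o$ in one $N$-orbit, the degree of $\bar X$ is smaller than that of $X$.

Let $F$ be $U$-invariant, with image $\bar F$ in $\bar X$. Then $\bar F$ is $UN$-invariant, and $|F|/|N.o|\le|\bar F|\le|F|$. Each edge of $\partial\bar F$ lifts to an edge of $\partial F$, so $\varepsilon(\bar F)\le|N.o|\,\varepsilon(F)$. The pair $(\bar G,\bar X)$ thus satisfies the hypothesis. By induction, $\bar G$ has a compact open normal subgroup, and its preimage in $G$ is compact, open and normal. ∎

*Proof of Theorem 1.1.* As noted in Section 2.2, we may take $G$ to be a closed subgroup of $\operatorname{Aut}(X)$. The graph $X$ is infinite, since $G$ is not compact. Part (1) is the contrapositive of Theorem 5.1. Let $c_1$ be the constant it provides.

For (2), put $a_n:=\log(2|B_n|)$. Balls are $U$-invariant, and $|\partial B_n|\le d(|B_{n+1}|-|B_n|)$. By (1),
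$$a_{n+1}-a_n\ge\log\Big(1+\frac{c_1}{d\,a_n}\Big)\ge\frac{c_2}{a_n}$$
for some $c_2>0$ independent of $n$. Hence $a_n^2\ge2c_2n$. Since $\log|B_n|\ge a_n/2$ for $n\ge1$, part (2) follows.

For (3), we apply (1) to the set given by Lemma 2.4 and obtain $c_1\le12d\,\lambda_n^{3/2}n^{-1/2}$. Thus $\lambda_n\ge c_3n^{1/3}$ for some $c_3>0$. As $p_{2n}\le p_2\le1/2$, we have $-\log p_{2n}\ge\lambda_n/3$, and (3) follows. ∎

## 6. Examples

**Example 6.1.** Let $k:=\mathbb F_p(\!(t)\!)$, and let $G:=(k\times k)\rtimes\mathbb Z$, where a generator of $\mathbb Z$ acts by $(a,b)\mapsto(ta,t^{-1}b)$. Every non-trivial element of $k\times k$ has an unbounded conjugacy class, so $G$ has no compact open normal subgroup.

The Diestel–Leader graph $\mathrm{DL}(p,p)$ is a Cayley–Abels graph for $G$. It is also a Cayley graph of $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$; see [25]. Its return probability satisfies $-\log p_{2n}\asymp n^{1/3}$ by [15]. The bound in Theorem 1.1(3) is therefore attained.

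**Example 6.2.** Fix an integer $\beta\ge1$, and let $X$ be the standard Cayley graph of $\mathbb Z\wr\mathbb Z^\beta$. The compact group $U:=\{\pm1\}^{\mathbb Z^\beta}$ acts on $X$ by changing the signs of the lamps. Let $G$ be the group generated by $U$ and $\mathbb Z\wr\mathbb Z^\beta$. It is closed and vertex transitive, with vertex stabiliser $U$.

A non-trivial element of $U$ has a commutator with a lamp that generates an infinite discrete subgroup. Hence $\operatorname{Rad}_{\mathcal{LE}}(G)\cap U=\{1\}$. The ball $B_n$ detects exactly the signs at distance less than $n$ from the origin of $\mathbb Z^\beta$, so $h(n)\asymp n^\beta$. By [15],
$$-\log p_{2n}\asymp n^{\beta/(\beta+2)}(\log n)^{2/(\beta+2)}.$$
For $\alpha=\beta/(\beta+2)$ we have $2\alpha/(1-\alpha)=\beta$. These groups thus attain the exponent in Corollary 1.6(2), up to the logarithmic factor.

## 7. Applications

*Proof of Corollary 1.2.* The graph $X$ is a Cayley–Abels graph for $\operatorname{Aut}(X)$, so Theorem 1.1 provides a compact open normal subgroup $K$. A profinite-by-discrete second countable group is elementary by definition. The orbits of $K$ are finite and of equal diameter, so $X$ is quasi-isometric to the quotient graph $X/K$. The discrete group $\operatorname{Aut}(X)/K$ acts on $X/K$ vertex transitively with finite stabilisers. It is therefore finitely generated and quasi-isometric to $X$. ∎

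Shalom and Tao [17] give a constant $c>0$ such that a finitely generated group is virtually nilpotent if $|B_n|\le n^{c(\log\log n)^c}$ for some $n>1/c$. Corollary 1.2 transfers this to graphs, for instance with $c':=c/2$.

**Corollary 7.1.** *There is $c'>0$ such that a connected, locally finite, vertex-transitive graph has polynomial growth if $|B_n|\le n^{(\log\log n)^{c'}}$ for infinitely many $n$.*

*Proof of Corollary 1.3.* Let $G$ act on a Cayley–Abels graph $X$ for $G/G^\circ$. Choose $k$ such that $S^k.o$ contains the neighbours of $o$. Let $W\subseteq S$ be a compact identity neighbourhood that fixes $o$. Each vertex of $B_n$ has the form $g.o$ with $g\in S^{kn}$, and distinct vertices give disjoint sets $gW$. Hence $|B_n|\,\mu(W)\le\mu(S^{kn+1})$.

By Theorem 1.1(2), $G/G^\circ$ has a compact open normal subgroup. Its preimage $H$ is an almost connected open normal subgroup of $G$. By the structure theory of almost connected groups [10, 14], $H$ has a largest compact normal subgroup $K$, and $H/K$ is a Lie group. The subgroup $K$ is normal in $G$, and $G/K$ has the Lie group $H/K$ as an open subgroup. ∎

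*Proof of Corollary 1.6.* For (1), some $j<n$ has $\log(|B_{j+1}|/|B_j|)=O(n^{\alpha-1})$. The ball $F:=B_j$ then has $\varepsilon(F)=O(n^{\alpha-1})$ and $\log|F|=O(n^\alpha)$. Theorem 1.5 gives $h(\lfloor c'n^{1-\alpha}\rfloor)=O(n^\alpha)$ for some $c'>0$, which is the required bound.

For (2), Lemma 2.4 supplies a $U$-invariant set $F$ with $\varepsilon(F)=O(n^{(\alpha-1)/2})$ and $\log|F|=O(n^\alpha)$. We conclude in the same way. ∎

## 8. Kazhdan groups

In this section, $G$ is an arbitrary t.d.l.c. group. Section 4 counted factors in a subnormal series of a compact open subgroup. The non-abelian simple factors can be represented by canonical subgroups, and $G$ permutes these.

### 8.1. Preliminaries

**Definition 8.1.** A profinite group $W$ is **single-headed** if it has an open normal subgroup $M(W)$ such that $W/M(W)$ is non-abelian simple and $M(W)$ contains every proper closed normal subgroup of $W$. For a profinite group $U$, we write $\mathcal W(U)$ for the set of its single-headed closed subnormal subgroups.

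**Lemma 8.2** (cf. Wielandt [24]). *Let $A$ be a profinite group, and let $\phi:A\to T$ be a continuous homomorphism onto a non-abelian finite simple group. There is exactly one $W\in\mathcal W(A)$ with $\phi(W)=T$, and it is normal in $A$.*

*Proof.* If two closed normal subgroups map onto $T$, then so does their commutator, and hence their intersection. By compactness, there is a smallest closed normal subgroup $W$ of $A$ that maps onto $T$.

In the same way, $W$ has a smallest closed normal subgroup that maps onto $T$. That subgroup is normalised by $A$, so it equals $W$. Every proper closed normal subgroup of $W$ therefore lies in $\ker\phi$, and $W\in\mathcal W(A)$.

For uniqueness, it suffices to show that any $W'\in\mathcal W(A)$ with $\phi(W')=T$ lies in every closed subnormal subgroup $S$ with $\phi(S)=T$. By induction along a subnormal series, we may assume $S\trianglelefteq A$. Since $W'$ is subnormal, a long enough iterated commutator $[S,W',\dots,W']$ lies in $S\cap W'$. It maps onto $T$, because $T$ is perfect. Thus $S\cap W'$ is a closed normal subgroup of $W'$ not contained in $W'\cap\ker\phi=M(W')$. It follows that $W'\le S$. ∎

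**Lemma 8.3.** *Let $U$ be a profinite group.*

1. *If $V\trianglelefteq U$ is open, then $\mathcal W(V)$ is a cofinite subset of $\mathcal W(U)$.*
2. *Every $W\in\mathcal W(U)$ has an open normaliser.*
3. *If $K\trianglelefteq U$ is closed, then $U/K$ is prosolvable if and only if $K$ contains every member of $\mathcal W(U)$.*

*Proof.* The set $\mathcal W(V)$ consists of the members of $\mathcal W(U)$ contained in $V$. Take $W\in\mathcal W(U)$ with $W\not\le V$. Then $W\cap V\le M(W)$, so $WV/M(W)V\simeq W/M(W)$. By Lemma 8.2, $W$ is normal in $WV$ and is determined by the pair $(WV,M(W)V)$. There are finitely many such pairs, which proves (1). Every $W\in\mathcal W(U)$ fails to lie in some open normal subgroup $V$, so (2) also follows.

For (3), if $W\not\le K$, then $WK/K$ has a non-abelian simple continuous quotient, so $U/K$ is not prosolvable. Conversely, if $U/K$ is not prosolvable, then some open subnormal subgroup $A\ge K$ has a non-abelian simple continuous quotient in which $K$ has trivial image. Lemma 8.2 gives $W\in\mathcal W(A)\subseteq\mathcal W(U)$ with $W\not\le K$. ∎

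### 8.2. The structure theorem

Let $\mathcal W$ be the union of the sets $\mathcal W(U)$ over all compact open subgroups $U$ of $G$. The group $G$ acts on $\mathcal W$ by conjugation, with open stabilisers by Lemma 8.3(2).

Any two compact open subgroups $U$ and $V$ have a common open subnormal subgroup. Indeed, take an open $N\trianglelefteq V$ inside $U$, and then an open $N'\trianglelefteq U$ inside $N$. By Lemma 8.3(1), the symmetric difference $\mathcal W(U)\mathbin\triangle\mathcal W(V)$ is therefore finite. We fix a compact open subgroup $U$ and put
$$\ell(g):=|\mathcal W(U)\mathbin\triangle\mathcal W(gUg^{-1})|.$$

The group $G$ now acts continuously by isometries on the real affine Hilbert space
$$\mathcal H:=\mathbf 1_{\mathcal W(U)}+\ell^2(\mathcal W),$$
and $g$ moves the point $\mathbf 1_{\mathcal W(U)}$ a distance $\sqrt{\ell(g)}$. See [5] for the general theory of such actions.

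**Theorem 8.4.** *The function $\ell$ is bounded if and only if $G/K$ is locally prosolvable for some compact normal subgroup $K$.*

*Proof.* Suppose such a $K$ exists, and take a compact open $V\ge K$ with $V/K$ prosolvable. By Lemma 8.3(3), $\mathcal W(V)=\mathcal W(K)$. This set is $G$-invariant, so $\ell\le2|\mathcal W(U)\mathbin\triangle\mathcal W(V)|$.

Conversely, suppose $\ell$ is bounded. The circumcentre of a bounded orbit in $\mathcal H$ is a $G$-invariant function $f$. The set $\mathcal T:=\{W\in\mathcal W\mid f(W)>1/2\}$ is $G$-invariant and differs from $\mathcal W(U)$ by a finite set. Let $W_1,\dots,W_n$ list the members of $\mathcal T$ not contained in $U$, and let $N$ be the abstract subgroup generated by all members of $\mathcal T$. Then $N$ is normal in $G$.

**Claim.** *$N$ has compact closure.*

*Proof of Claim.* We adapt the proof of Dietzmann's lemma [7]. Write a coset in $NU/U$ as $y_1\cdots y_mU$, where each $y_j$ lies in a member of $\mathcal T$ and $m$ is minimal. The identity $yz=(yzy^{-1})y$ lets us move any factor to the right without changing it. The factors it passes are replaced by conjugates, which still lie in members of $\mathcal T$.

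No $y_j$ lies in $U$, since it could be moved to the end and deleted. No two factors lie in the same $W_i$, since they could be made adjacent and merged. Hence $m\le n$, and $N$ lies in the compact set $(\{1\}\cup W_1\cup\dots\cup W_n)^nU$. ∎

Put $K:=\overline N$. Choose an open $V\trianglelefteq U$ that contains none of the finitely many members of $\mathcal W(U)\setminus\mathcal T$. Every member of $\mathcal W(V)$ then lies in $K$. By Lemma 8.3(3), the open subgroup $VK/K\simeq V/(V\cap K)$ of $G/K$ is prosolvable. ∎

*Proof of Theorem 1.7.* By Delorme's theorem [1, Theorem 2.12.4], every continuous affine isometric action of a group with property (T) on a real Hilbert space has a fixed point. Hence $\ell$ is bounded, and Theorem 8.4 provides $K$. If $G$ is topologically simple, then either $K$ is trivial or $G=K$ is finite. In both cases $G$ is locally prosolvable. ∎

**Question 8.5.** Must a topologically simple t.d.l.c. group with property (T) have an open pro-$p$ subgroup for some prime $p$? Prosolvable cannot be replaced by solvable in Theorem 1.7, as $\mathrm{PSL}_3(\mathbb Q_p)$ shows; see also [22].
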